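# The Exact Price of Assumption-Lean Honest Inference for Regression $Z$-functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** How short can a confidence interval for one regression coefficient be if its coverage may rely only on a moment condition on the score at the target? We determine the exact order of this length. For a convex loss whose derivative has $L^2$-smoothness $h$, and for $d\le n^{1-\gamma}$ covariates, the optimal length at the Gaussian linear model is
$$\frac1{\sqrt n}+\sqrt{\frac{d\log\log n}{n}}\Big(\frac{d}{n\log n}\Big)^{h/2}$$
up to constants. Root-$n$ assumption-lean inference therefore has a critical dimension set by the loss. For Huber and expectile regression it is $(n\log n)^{3/5}(\log\log n)^{-2/5}$. The upper bound comes from a new test inversion procedure. It is valid in every dimension with no condition on the design, the curvature or the smoothness of the distribution, and it attains the displayed length in general misspecified models. For least squares and logistic regression it matches the oracle Wald interval, up to a factor arbitrarily close to one, for $d\le n^{1-\gamma}$ and any fixed $\gamma>0$.

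## 1 Introduction

Let $Z_i=(X_i,Y_i)$, $i\in[n]$, be independent with law $P$ and $X_i\in\mathbb R^d$. Let $\varphi(y,t)$ be a known function that is nondecreasing in $t$. We study a contrast $\xi^\top\theta_0$, $\|\xi\|=1$, of a root of
$$\mathbb E_P[\psi(Z,\theta_0)]=0,\qquad \psi(Z,\theta)=X\,\varphi(Y,X^\top\theta).\tag{1}$$
Least squares, logistic, Huber, expectile and quantile regression all have this form. No model for $Y$ given $X$ and no sparsity is assumed.

Equation (1) can be tested at any given $\theta$ with a one-dimensional central limit theorem. Inverting such tests gives coverage over a very large class. Let $\mathcal L(K)$ be the set of pairs $(P,\theta_0)$ that satisfy (1) and the Lyapunov condition
$$\mathbb E|a^\top\psi(Z,\theta_0)|^3\le K^3\big(\mathbb E|a^\top\psi(Z,\theta_0)|^2\big)^{3/2}<\infty\quad\text{for all }a\in\mathbb R^d.$$
We call an interval *assumption-lean honest* if
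$$\sup_{(P,\theta_0)\in\mathcal L(K)}\mathbb P_P\big(\xi^\top\theta_0\notin\widehat{\rm CI}\big)\le\alpha .\tag{2}$$

The class $\mathcal L(K)$ contains unidentified problems, so no interval is short on all of it. The question is how short an interval satisfying (2) can be when the data happen to come from a regular distribution. Chang and Kuchibhotla (2024) obtained length $n^{-1/2}+d/n$ for least squares. They noted that sharp intervals for contrasts were unavailable when $d$ is close to $n$, and they described a trade-off between robustness and efficiency. We identify that trade-off. It is governed by
$$\eta_{n,d}(h)=\sqrt{\frac{d\log\log n}{n}}\Big(\frac{d}{n\log n}\Big)^{h/2},$$
where $h$ is the smoothness of the score in quadratic mean.

### 1.1 Literature Review

**Inference by Test Inversion.** The approach goes back to Anderson and Rubin (1949). Chaudhuri and Zivot (2011) combine a preliminary confidence set with an efficient score test for smooth moments in fixed dimension. Chernozhukov, Hansen and Jansson (2009) give finite-sample sets for correctly specified quantile regression. Takatsu and Kuchibhotla (2025) give dimension-agnostic sets for the whole parameter vector.

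The closest work is Chang and Kuchibhotla (2024). We take from it the Lyapunov condition, the projection of an intersection of acceptance regions, and the comparison with the Wald interval in one-sided Hausdorff distance. Our tests (T1) and (T3) are variants of their Gateaux-normalized and directional tests.

**Bias Correction in Increasing Dimensions.** He and Shao (2000) give Bahadur representations for smooth and nonsmooth scores. Correcting the leading bias yields normal limits up to about $d=n^{2/3}$, both for least squares (Chang, Kuchibhotla and Rinaldo, 2023) and for smooth $Z$-estimators (Lin et al., 2024). Higher-order corrections are developed by Robins et al. (2008), Koltchinskii and Li (2023) and Bonhomme et al. (2026). For least squares, Chang and Kuchibhotla (2026) reach $d\log^2n=o(n)$ under fourth moments, a somewhat wider range than that of our length bound. In these works coverage depends on the regularity conditions that control the bias, so they do not address (2).

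Our estimator borrows three ideas:

- Evaluating a Taylor polynomial at independent estimators, as in Koltchinskii and Li (2023).
- Approximating a nonsmooth function by a polynomial of logarithmic degree, as in Lepski, Nemirovski and Spokoiny (1999).
- Nesting independent copies in a fixed-point iteration, as in multilevel Picard schemes (E et al., 2019).

The main new step turns the error of this estimator into tests that remain valid without regularity.

**Lower Bounds for Adaptive Intervals.** Requiring coverage on a large class and short length on a small one is the adaptation problem of Low (1997) and Cai and Low (2004). High-frequency perturbations of Gaussian noise appear in the computational lower bounds of Bruna et al. (2021) and Diakonikolas et al. (2025). Our bound is information-theoretic and uses the second moment method. Its iterated logarithm is analogous to the $\sqrt{\log k}$ detection threshold for spiked tensors of order $k$ (Perry, Wein and Bandeira, 2020).

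### 1.2 Main Contributions

**Coverage in Every Dimension.** We construct an interval whose miscoverage over $\mathcal L(K)$ exceeds $\alpha$ by at most $n^{-1/2}$ times a power of $\log n$, whatever $d$ is (Theorem 1).

**Width under Misspecification.** At regular distributions, this interval lies within $C\eta_{n,d}(h)+o_P(n^{-1/2})$ of the oracle Wald interval (Theorem 2). The procedure does not use $h$.

**A Matching Lower Bound.** For every convex loss whose derivative has bounded unit increments, we bound the length of any interval satisfying (2) from below by the high-frequency energy of the score (Theorem 3). The two bounds agree, including both logarithmic factors (Theorem 4). Among losses that are smooth at infinity, honesty costs nothing in rate at all polynomial dimensions below $n$ if and only if the loss is infinitely differentiable.

### 1.3 Outline

Section 2 gives the procedure and its guarantees. Section 3 gives the lower bound and the exact order. Section 4 treats examples, and Section 5 concludes. Proofs are in Appendix A and auxiliary results in Appendix B.

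**Notations.** The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_{L^2}$ refers to Lebesgue measure. For $I\subseteq[n]$, $\mathbb P_I$ is the average over $i\in I$, and $\bar\psi_I(\theta)=\mathbb P_I\psi(Z,\theta)$. We write $\mathcal Ff(\omega)=\int f(t)e^{i\omega t}dt$. The standard normal law has density $\nu$, distribution function $\Phi$ and upper quantile $z_\alpha$. A variable $W$ is $C$-sub-Gaussian if $\mathbb Ee^{W^2/C^2}\le2$. For intervals, ${\rm Haus}(S\to S')=\sup_{s\in S}\inf_{s'\in S'}|s-s'|$, taken to be zero if $S$ is empty. Finally, $\mathsf e_j(x_1,\dots,x_k)$ is the average of the products of $j$ distinct arguments, with $\mathsf e_0=1$.

## 2 Inference for One-Dimensional Contrasts

We impose one condition on the known function $\varphi$ throughout.

**(M)** The function $\varphi$ is measurable and nondecreasing in $t$, and $\varphi(y,t+1)-\varphi(y,t)\le C_0$ for all $y,t$.

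### 2.1 Construction based on Trees of Independent Estimators

The plan is to write the error $\hat\theta-\theta$ of an estimator, for *every* candidate $\theta$, as a combination of block averages of $\psi(Z,\theta)$ plus a small remainder. The coefficient of each average will not involve that block. At a root, each term is then conditionally centered and can be tested with no regularity.

Fix $\delta\in(0,1/2)$ and an integer $A\ge2$. Fix a real even Schwartz function $\mathsf k$ with $\mathcal F\mathsf k=1$ on $[-1/2,1/2]$ and $\mathcal F\mathsf k=0$ outside $[-1,1]$. Put
$$\varphi_\lambda(y,t)=\int\varphi(y,t-s/\lambda)\,\mathsf k(s)\,ds,\qquad\rho_\lambda=\varphi-\varphi_\lambda .$$
Derivatives are taken in $t$. Set
$$D=\lceil\log n\rceil,\qquad r=\sqrt{(d+D^2)/n},\qquad T_l=A^2rD^{(l+1)/2},\qquad\lambda_l=\frac{D}{AT_l}.$$

*Splitting.* Take two complete $D$-ary trees, indexed by $b\in\{1,2\}$, with roots $o_b$ at level $0$ and leaves at level $A$. The children of a node $v$ are $v1,\dots,vD$. Choose the following disjoint blocks of indices:

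- $I_{\rm pil}$ and $I_{\rm loc}$, each of size $\lfloor\delta n/4\rfloor$;
- $I_v$ of size $\lfloor(1-\delta)n/2\rfloor$ for each root $v$;
- $I_v$ of size $\lfloor\delta n/(4AD^l)\rfloor$ for each node $v$ at level $1\le l<A$.

Write $\mathbb P_v,\bar\psi_v$ for averages over $I_v$. Let $I_0=I_{o_1}\cup I_{o_2}$, and let $\mathcal I_b$ be the union of the blocks of tree $b$.

*Pilot.* Let $\tilde\theta$ be the minimum-norm minimizer of the convex function $\theta\mapsto\mathbb P_{I_{\rm pil}}\int_0^{X^\top\theta}\varphi(Y,t)\,dt$, or $0$ if there is no minimizer. Let $Q$ be the pseudoinverse of $\mathbb P_{I_{\rm pil}}[XX^\top\varphi'_{1/r}(Y,X^\top\tilde\theta)]$.

*Recursion.* At a leaf, set $\hat\theta_v=\tilde\theta$. For $v$ at level $l<A$ and $i\in I_v$, put $u_{ik}=X_i^\top(\hat\theta_{vk}-\tilde\theta)$ and
$$B_i(x_1,\dots,x_D)=\sum_{j=0}^D\frac{\varphi^{(j)}_{\lambda_l}(Y_i,X_i^\top\tilde\theta)}{j!}\,\mathsf e_j(x_1,\dots,x_D),$$
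$$\hat\theta_v=\frac1D\sum_{k=1}^D\hat\theta_{vk}-Q\,\mathbb P_v\big[X_iB_i(u_{i1},\dots,u_{iD})\big].$$
The function $B_i$ is affine in each argument, and on the diagonal it is a Taylor polynomial of the smoothed score.

*Coefficients.* For a candidate $\theta$, write $X_i^\top(\theta-\tilde\theta)=w_i+s_i$, where $w_i$ is the nearest point of $[-T_0,T_0]$. For $i\in I_v$, define
$$g_{ik}(\theta)=\sum_{j=0}^{D-1}\frac{\varphi^{(j+1)}_{\lambda_l}(Y_i,X_i^\top\tilde\theta)}{j!}\,\mathsf e_j(u_{i1},\dots,u_{i,k-1},\underbrace{w_i,\dots,w_i}_{D-k}),$$
$$M_{vk}(\theta)=\frac1D\Big(\mathrm{Id}-Q\,\mathbb P_v[X_iX_i^\top g_{ik}(\theta)]\Big).$$
Set $\Pi_{o_b}=\mathrm{Id}$ and $\Pi_{vk}=\Pi_vM_{vk}$. These matrices depend on $\theta$.

**Lemma 1.** *Let $\bar g_i=D^{-1}\sum_kg_{ik}$ and*
$$\mathcal R_v(\theta)=\mathbb P_v\big[X_i\{\varphi(Y_i,X_i^\top\theta)-B_i(w_i,\dots,w_i)-s_i\bar g_i\}\big].$$
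*For every $\theta$ and every internal node $v$,*
$$\hat\theta_v-\theta=\sum_kM_{vk}(\hat\theta_{vk}-\theta)-Q\bar\psi_v(\theta)+Q\mathcal R_v(\theta).\tag{3}$$
*Consequently, with sums taken over tree $b$,*
$$\hat\theta_{o_b}-\theta=-\sum_{v\ \rm internal}\Pi_vQ\{\bar\psi_v(\theta)-\mathcal R_v(\theta)\}+\sum_{v\ \rm leaf}\Pi_v(\tilde\theta-\theta).\tag{4}$$
*For fixed $\theta$, the matrix $\Pi_v$ does not depend on the observations in $I_v$.*

*Tests.* Say that a block and a direction $(I,a)$ *accept* $\theta$ if
$$|a^\top\bar\psi_I(\theta)|\le D|I|^{-1/2}\,\mathbb P_I|a^\top\psi(Z,\theta)|.$$
Let $\zeta_b(\theta)=\sum_{i\in\mathcal I_{3-b}}s_iX_i$. We *retain* $\theta$ if the following hold.

**(T1)** The pair $(I_{\rm loc},\theta-\tilde\theta)$ accepts $\theta$.

**(T2)** For $b=1,2$, every internal node $v$ of tree $b$, and both $a\in\{\xi,\zeta_b(\theta)\}$, the pair $(I_v,Q\Pi_v^\top a)$ accepts $\theta$.

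**(T3)** We have $|\xi^\top Q\bar\psi_{I_0}(\theta)|\le z_{\alpha/2}|I_0|^{-1/2}\hat\sigma(\theta)$, where $\hat\sigma^2(\theta)=\mathbb P_{I_0}(\xi^\top Q\psi(Z,\theta))^2$.

The interval $\widehat{\rm CI}_\alpha$ is the closed convex hull of $\{\xi^\top\theta:\theta\text{ is retained}\}$. Its endpoints are universally measurable.

The directions $\zeta_b$ deal with a difficulty that arises when $d\gg\sqrt n$. A candidate close to $\tilde\theta$ can still move some fitted values $X_i^\top\theta$ far, and the Taylor expansion fails at those points. Each tree is used to reject the candidates that do this to the other tree.

### 2.2 Non-asymptotic Coverage Guarantee

**Theorem 1.** *Assume (M). There are $C$ and $n_0$, depending only on $(K,A,\delta)$, such that for all $n\ge n_0$, $d\ge1$, unit vectors $\xi$ and $\alpha\in(0,1)$,*
$$\sup_{(P,\theta_0)\in\mathcal L(K)}\mathbb P_P\big(\xi^\top\theta_0\notin\widehat{\rm CI}_\alpha\big)\le\alpha+\frac{C(\log n)^{2A}}{\sqrt n}.$$

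The pilot need not be consistent, the root need not be unique, and $d$ may exceed $n$. Lowering the nominal level by the last term gives (2) exactly for large $n$.

### 2.3 Width Analysis

The following conditions are used only to bound the length. Let $m(x,t)=\mathbb E[\varphi(Y,t)\mid X=x]$ and $h\ge1/2$.

**(R1)** Equation (1) holds. The variables $\varphi(Y,X^\top\theta_0)$ and $a^\top X$, $\|a\|=1$, are $C_0$-sub-Gaussian.

**(R2)** For all $\lambda\ge1$, all $y,t$ and almost all $x$,
$$|\rho_\lambda(y,t)|\le C_0\lambda^{1/2-h},\qquad\mathbb E[\rho_\lambda^2(Y,t)\mid x]\le C_0\lambda^{-2h},\qquad|\mathbb E[\rho_\lambda(Y,t)\mid x]|\le C_0\lambda^{-1-h}.$$

**(R3)** The matrices $J=\mathbb E[XX^\top m'(X,X^\top\theta_0)]$ and $V={\rm Var}\,\psi(Z,\theta_0)$ have smallest eigenvalues at least $1/C_0$.

Condition (R2) says that the score has smoothness $h$ in quadratic mean. The case $h=1/2$ allows jumps. It implies that $m'$ exists (Lemma B.1), and Section 4 gives primitive conditions for it. With $\sigma^2=\xi^\top J^{-1}VJ^{-1}\xi$, define the oracle Wald interval
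$${\rm CI}^{\rm or}_\alpha=\Big[\xi^\top\theta_0-\xi^\top J^{-1}\bar\psi_{I_0}(\theta_0)\ \pm\ z_{\alpha/2}\,\sigma/\sqrt{|I_0|}\Big].$$

**Theorem 2.** *Fix $\gamma\in(0,1)$. There is $A_0=A_0(\gamma,\delta,C_0)$ with the following property. For every $A\ge A_0$, $h\ge1/2$ and $\alpha\in(0,1)$, there is a constant $C_*$ such that*
$${\rm Haus}\big(\widehat{\rm CI}_\alpha\to{\rm CI}_\alpha^{\rm or}\big)\le C_*\,\eta_{n,d}(h)+o_P(n^{-1/2}),$$
*uniformly over $d\le n^{1-\gamma}$, unit vectors $\xi$, and problems satisfying (M) and (R1)–(R3).*

The first term is $o(n^{-1/2})$ exactly when $d=o(d_h(n))$, where
$$d_h(n)=\Big\{\frac{(n\log n)^h}{\log\log n}\Big\}^{1/(1+h)}.$$
In that range the length is at most $2z_{\alpha/2}\sigma\{1+o_P(1)\}/\sqrt{(1-\delta)n}$, and $\delta$ may be as small as desired.

The rate can be read off from the construction. The parameter is known to accuracy $r$, and polynomials of degree $\log n$ remove the part of the score with frequency below $\lambda_0\asymp\sqrt{\log n}/r$. The rest has size $\lambda_0^{-h}$ in quadratic mean. It must be maximized over a ball whose entropy at scale $1/\lambda_0$ is of order $d\log\log n$.

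## 3 The Optimal Width

We now take $\varphi(y,t)=\ell'(t-y)$, where $\ell'$ is the right derivative of a convex loss. Call $\ell$ *admissible* if $\ell'$ is nonconstant and satisfies (M) for some $C_0$. Let $G_\theta$ be the Gaussian linear model
$$X\sim N(0,\mathrm{Id}),\qquad Y=X^\top\theta-\varepsilon,\qquad\varepsilon\sim N(0,1)\text{ independent of }X.$$
Under $G_\theta$ the root is $\theta$. The Lyapunov ratio is a number $K_\ell$ that depends only on $\ell$.

Fix $K>K_\ell$ and $\alpha\in(0,1/4)$. Define $W_{n,d}(\ell)$ as the infimum of all $w$ for which some interval satisfies (2) and
$$\inf_{\theta\in\mathbb R^d}\mathbb P_{G_\theta}\big({\rm length}(\widehat{\rm CI})\le w\big)\ge1/2.$$
By rotation invariance, $W_{n,d}$ does not depend on $\xi$. If coverage were required only under $G_\theta$, the classical $t$-interval would give order $n^{-1/2}$ for all $d\le n/2$. Any excess is therefore the cost of (2).

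### 3.1 A Lower Bound for Every Admissible Loss

Define the energy of the score at frequency $\lambda$ by
$$\mathcal E_\ell(\lambda)^2=\int_{\lambda\le|\omega|\le2\lambda}\big|\mathbb E[\ell'(\varepsilon)e^{i\omega\varepsilon}]\big|^2d\omega .$$

**Theorem 3.** *For every admissible $\ell$ there are $c>0$ and $n_0$ such that, for $n\ge n_0$, we have $W_{n,d}(\ell)\ge c/\sqrt n$ for all $d$, and*
$$W_{n,d}(\ell)\ge c\sqrt{\frac{d\log\log n}{n}}\ \mathcal E_\ell(\lambda)$$
*whenever $d\ge\log n$ and $3\sqrt{n\log n/d}\le\lambda\le n/(d\log n)$.*

The proof uses coverage only at laws whose density with respect to some $G_\theta$ is uniformly $1+o(1)$. Adding light tails or bounded conditional densities to the definition of $\mathcal L(K)$ would not remove the bound.

### 3.2 The Exact Order

Call an admissible loss *smooth at infinity* if $\ell'=q+q_\infty$, where $q$ has compact support and every derivative of $q_\infty$ of order at least one exists and is bounded. Put
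$$\mathcal T_q(\lambda)^2=\int_{|\omega|\ge\lambda}|\mathcal Fq(\omega)|^2d\omega.$$
We say that $\ell$ has *order* $h$ if $\mathcal T_q(\lambda)\asymp\lambda^{-h}$ as $\lambda\to\infty$. This does not depend on the decomposition. Since $q$ has bounded variation, $\mathcal T_q(\lambda)=O(\lambda^{-1/2})$ always holds.

**Theorem 4.** *Let $\ell$ be admissible and smooth at infinity.*

1. *If $\ell$ has order $h$, then for every $\gamma\in(0,1)$, uniformly over large $n$ and $1\le d\le n^{1-\gamma}$,*
$$W_{n,d}(\ell)\asymp\frac1{\sqrt n}+\sqrt{\frac{d\log\log n}{n}}\Big(\frac{d}{n\log n}\Big)^{h/2}.$$
*In this range, length $O(n^{-1/2})$ is attainable if and only if $d=O(d_h(n))$.*

2. *In general, let $h_*=\sup\{h:\mathcal T_q(\lambda)=O(\lambda^{-h})\}\in[1/2,\infty]$ and $\kappa_*=1-1/(1+h_*)$. Let $d=\lfloor n^\kappa\rfloor$ with $\kappa\in(0,1)$. As $n\to\infty$, the sequence $\sqrt n\,W_{n,d}(\ell)$ stays bounded if $\kappa<\kappa_*$ and has infinite upper limit if $\kappa>\kappa_*$. Moreover, $\kappa_*=1$ if and only if $\ell$ is infinitely differentiable.*

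A single point of nonsmoothness in the loss thus creates a polynomial barrier, although the data are Gaussian and the population risk is analytic.

## 4 Applications

### 4.1 Misspecified Linear and Generalized Linear Models

Let $\varphi(y,t)=\mathsf m(t)-y$, where $\mathsf m$ is nondecreasing and has bounded derivatives of every order at least one. This covers least squares and logistic regression.

**Corollary 1.** *Fix $\gamma\in(0,1)$ and take $A$ large enough. The coverage bound of Theorem 1 holds for every $d$. Under (R1) and (R3), uniformly over $d\le n^{1-\gamma}$,*
$${\rm Haus}(\widehat{\rm CI}_\alpha\to{\rm CI}^{\rm or}_\alpha)=o_P(n^{-1/2}).$$

For sub-Gaussian data this removes the term $d/n$ from the width bound of Chang and Kuchibhotla (2024). For logistic regression it extends root-$n$ inference beyond the exponent $2/3$ of Lin et al. (2024) to every exponent below one. The sub-Gaussian and curvature conditions play no part in coverage.

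### 4.2 Misspecified Robust Regression

**Corollary 2.** *Let $\ell$ have order $h$. Assume (R1), (R3), and that $Y$ given $X=x$ has an absolutely continuous density $p(\cdot\mid x)$ with $\int p'(y\mid x)^2dy\le C_0$. Then the conclusion of Theorem 2 holds for $A$ large enough.*

The interval therefore has oracle length for $d=o(d_h(n))$. By Theorem 4, no assumption-lean honest interval has root-$n$ length at the Gaussian model when $d_h(n)\ll d\le n^{1-\gamma}$. The standard losses give the following thresholds.

| Loss | $h$ | Critical dimension $d_h(n)$ |
|---|---|---|
| Quantile | $1/2$ | $(n\log n)^{1/3}(\log\log n)^{-2/3}$ |
| $L^p$, $1<p<2$ | $p-1/2$ | $(n\log n)^{\frac{2p-1}{2p+1}}(\log\log n)^{-\frac2{2p+1}}$ |
| Huber; expectile of level $\ne1/2$ | $3/2$ | $(n\log n)^{3/5}(\log\log n)^{-2/5}$ |

## 5 Conclusions

For regression $Z$-functionals, the cost of requiring coverage under a Lyapunov condition alone is determined by the smoothness of the loss. For smooth losses there is no cost in rate at any polynomial dimension below $n$. For losses of finite order the cost is $\eta_{n,d}(h)$, and one procedure attains it for every $h$.

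Several questions remain. The width bound assumes sub-Gaussian tails, $d\le n^{1-\gamma}$, and scores of the form (1). The estimators $\hat\theta_v$ are explicit given the pilot, but the endpoints of the interval solve a nonconvex problem, and we do not give an efficient algorithm. The constants are large, so the construction establishes what is attainable and is not tuned for practice.

## Appendix A. Proofs of Theorems

The standard facts (F1)–(F5) are stated at the start of Appendix B.

### A.1 Proof of Lemma 1

The derivative of $\mathsf e_j(x_1,\dots,x_D)$ in $x_k$ is $j/D$ times $\mathsf e_{j-1}$ of the other arguments. Change the arguments of $B_i$ from $w_i$ to $u_{ik}$ one at a time, in the order $k=1,\dots,D$. This gives
$$B_i(u_{i1},\dots,u_{iD})-B_i(w_i,\dots,w_i)=\frac1D\sum_kg_{ik}(u_{ik}-w_i).$$
Substituting $u_{ik}-w_i=X_i^\top(\hat\theta_{vk}-\theta)+s_i$ gives (3), and iterating gives (4).

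A factor $M_{v'k}$ of $\Pi_v$ uses only $I_{\rm pil}$, the block $I_{v'}$, and the subtrees of $v'1,\dots,v'(k-1)$. The node $v$ lies in the subtree of $v'k$, so $I_v$ is not used. ∎

### A.2 Proof of Theorem 1

It suffices to bound the probability that $\theta_0$ is not retained. At $\theta=\theta_0$, the direction in every test is a function of observations outside the block being tested. For (T2) this follows from Lemma 1 and from the fact that $\zeta_b$ uses only the pilot and the other tree.

Condition on those observations. The summands $W_i$ of the test are then i.i.d. and centered, with Lyapunov ratio at most $K$. If their variance is zero, the test accepts. Otherwise normalize the variance to one.

Cauchy–Schwarz gives $1\le\mathbb E|W|\,\mathbb E|W|^3$, so $\mathbb E|W|\ge K^{-3}$. For a block of size $N$, Chebyshev's inequality and the Berry–Esseen theorem give
$$\mathbb P\Big(\mathbb P_I|W|<\frac1{2K^3}\Big)\le\frac{4K^6}N,\qquad\mathbb P\Big(\sqrt N|\mathbb P_IW|>\frac D{2K^3}\Big)\le2\Phi\Big(-\frac D{2K^3}\Big)+\frac{K^3}{\sqrt N}.$$
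Outside these two events the pair accepts. There are at most $5D^A$ pairs in (T1) and (T2), and each has $N\ge cn/D^A$. Hence
$$\mathbb P\big(\theta_0\text{ fails (T1) or (T2)}\big)\le CD^{2A}/\sqrt n.\tag{A.1}$$
By (F1), the test (T3) fails with probability at most $\alpha+C/\sqrt n$. ∎

### A.3 Proof of Theorem 2

The following conventions also apply in Lemmas B.1–B.4.

- Constants $C$ depend only on $(\gamma,\delta,C_0)$ and the fixed kernel. In particular, they do not depend on $A$.
- Constants $C_*$ may also depend on $A$ and $h$, and $\Lambda$ denotes a quantity of the form $C_*(\log n)^{C_*}$.
- The values of $C$, $C_*$ and $\Lambda$ may change from line to line. We first fix $A$ large and then let $n\to\infty$.
- "With high probability" (w.h.p.) means outside an event of probability at most $\Lambda/n$. There are at most $\Lambda$ blocks, so such events can be intersected over blocks.

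Put
$$R=Ar,\qquad\mathbb B=\{\theta:\|\theta-\theta_0\|\le2R\},\qquad\epsilon=n^{-\gamma/5},\qquad\eta=r\sqrt{\log\log n}\,(r/\sqrt D)^h .$$
We have $D/\sqrt n\le r\le2n^{-\gamma/2}$, $(\Lambda r)^{-1}\le\lambda_l\le\Lambda/r$ and $\lambda_lT_l=D/A$. Every block has at least $n/\Lambda$ points. Considering $d\ge D^2$ and $d<D^2$ separately shows that $\eta\le C_*\eta_{n,d}(h)+o(n^{-1/2})$.

By (R1), the projections of $\psi(Z,\theta_0)$ are centered and sub-exponential. Apply (F2) on a $1/2$-net of the sphere. For fixed signs $\varsigma_i$ and $|I|\ge n/\Lambda$, this gives
$$\|\mathbb P_I[\varsigma_i\psi(Z_i,\theta_0)]\|\le Cr\sqrt{n/|I|}\quad\text{with probability at least }1-e^{-D^2}.\tag{A.2}$$
Condition (M) gives $|\varphi(y,t)-\varphi(y,t')|\le C_0(1+|t-t'|)$. With Lemma B.2 and Cauchy–Schwarz, it follows that w.h.p., for every block,
$$\sup_{\theta\in\mathbb B}\mathbb P_I|a^\top\psi(Z,\theta)|\le C\|a\|\quad\text{for all }a.\tag{A.3}$$

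**Step 1: the pilot.** Let $I\in\{I_{\rm pil},I_{\rm loc}\}$. By Lemma B.1, Lemma B.4 applies to $g=\varphi'_{1/r}(Y,X^\top\theta)$ with $\Gamma=C$. Hence w.h.p.
$$\sup_{\theta\in\mathbb B}\big\|\mathbb P_I[XX^\top\varphi'_{1/r}(Y,X^\top\theta)]-J\big\|\le\Lambda\sqrt r.\tag{A.4}$$
Integrate (A.4) along segments, and bound the contribution of $\rho_{1/r}$ by Lemma B.3. This yields
$$\sup_{\theta\in\mathbb B}\|\bar\psi_I(\theta)-\bar\psi_I(\theta_0)-J(\theta-\theta_0)\|\le\Lambda r^{3/2}\le r.\tag{A.5}$$
By (A.2), (A.5) and (R3), we have $(\theta-\theta_0)^\top\bar\psi_{I_{\rm pil}}(\theta)>0$ on a sphere about $\theta_0$ of radius $Cr\le R$. Since $\bar\psi_{I_{\rm pil}}$ is a subgradient of the convex pilot objective, minimizers exist and lie inside this sphere. Together with (A.4), w.h.p.
$$\|\tilde\theta-\theta_0\|\le Cr,\qquad\|Q-J^{-1}\|\le\Lambda\sqrt r,\qquad\|Q\|\le C.\tag{A.6}$$
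In particular, $\theta_0\in\tilde{\mathbb B}:=\{\theta:\|\theta-\tilde\theta\|\le R\}\subseteq\mathbb B$.

**Step 2: (T1) rejects every $\theta\notin\tilde{\mathbb B}$.** Write $\theta=\tilde\theta+ta$ with $\|a\|=1$ and $t>R$. Let $W_i(t)=a^\top\psi(Z_i,\tilde\theta+ta)$, which is nondecreasing in $t$ by (M). The map $x\mapsto x-D|I_{\rm loc}|^{-1/2}|x|$ is increasing. We may therefore replace $t$ by $R$ and use (A.2), (A.3), (A.5) and (A.6) to get
$$\mathbb P_{I_{\rm loc}}\big[W(t)-D|I_{\rm loc}|^{-1/2}|W(t)|\big]\ge R/C_0-Cr>0$$
for $A$ large. This holds simultaneously for all such $\theta$.

**Step 3: the recursion contracts.** Define $\mu_b(\theta)^2=d^{-1}\sum_{i\in\mathcal I_b}s_i^2$. We claim that w.h.p., for every internal node $v$ at level $l$ of tree $b$ and all $\theta\in\tilde{\mathbb B}$,
$$\|M_{vk}(\theta)\|\le\epsilon/D\quad(k\in[D]),\tag{A.7}$$
$$\|\mathcal R_v(\theta)\|\le\eta_l+\epsilon\mu_b(\theta)+Cn^{-2},\tag{A.8}$$
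$$\|\hat\theta_v-\theta_0+Q\bar\psi_v(\theta_0)\|\le r.\tag{A.9}$$
Here $\eta_0=C_*\eta$, and $\eta_l=\Lambda\eta$ for $l\ge1$. We argue by induction from level $A-1$ towards the root.

*The arguments of $B_i$.* We first show that w.h.p.
$$\frac1D\sum_k|u_{ik}|\le T_l\quad\text{for all }i\in I_v.\tag{A.10}$$
If $l=A-1$, all $u_{ik}$ vanish. Otherwise the left side equals $\max_\varsigma X_i^\top x_\varsigma$, where $\varsigma\in\{\pm1\}^D$ and $x_\varsigma=D^{-1}\sum_k\varsigma_k(\hat\theta_{vk}-\tilde\theta)$.

The children's blocks have equal sizes and together contain at least $\delta n/(8AD^l)$ points. Apply (A.2) to their union for each $\varsigma$, and use (A.6) and the bound (A.9) for the children. This gives $\max_\varsigma\|x_\varsigma\|\le Cr\sqrt{AD^l}$. The vectors $x_\varsigma$ are independent of $I_v$. By (R1), the conditional probability that (A.10) fails is at most $n2^{D+1}e^{-A^3D/C}\le1/n$.

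*Proof of (A.7).* Condition on the pilot and on the subtrees below $v$. Then $g_{ik}(\theta)$ is a fixed function of $(Z_i,\theta)$. Modify this function by setting all $u_k$ to zero at those $x$ where (A.10) fails. W.h.p. this changes no sample value.

Any $D-1$ or $D-2$ of the arguments of $\mathsf e_j$ now have mean absolute value at most $3T_l$. Maclaurin's inequality gives $|\mathsf e_j|\le(3T_l)^j$ and $|\partial_w\mathsf e_j|\le j(3T_l)^{j-1}$. The arguments depend on $X$ but not on $Y$. Put $\Gamma_0=Ce^{3\lambda_lT_l}\le Cn^{3/A}$. Summing the bounds of Lemma B.1 over $j$ gives
$$|g_k|\le\Gamma_0\lambda_l,\qquad\mathbb E[g_k^2\mid X]\le\Gamma_0^2\lambda_l,\qquad|\partial_wg_k|\le\Gamma_0\lambda_l^2\le n^2,$$
$$\big|\mathbb E[g_k\mid X]-m'(X,X^\top\theta_0)\big|\le\Gamma_0\lambda_l^{-1/2}+C|X^\top(\tilde\theta-\theta_0)|^{1/2}.$$
So Lemma B.4 applies with $\Gamma=\Lambda n^{3/A}$. With (A.6), it gives $D\|M_{vk}\|\le\Lambda n^{3/A}\sqrt r$. This is at most $\epsilon$ when $A>60/\gamma$.

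*Proof of (A.8).* Write $\tilde t=X^\top\tilde\theta$ and suppress $Y$. The expression in braces in $\mathcal R_v$ equals
$$\rho_{\lambda_l}(X^\top\theta)+\big[\varphi_{\lambda_l}(\tilde t+w+s)-\varphi_{\lambda_l}(\tilde t+w)-s\bar g\big]+\big[\varphi_{\lambda_l}(\tilde t+w)-B(w,\dots,w)\big].$$
The first term contributes at most $\eta_l$ by Lemma B.3. For $l=0$ this uses $|I_v|\asymp n$ and $\lambda_0=\sqrt D/(A^3r)$.

The second term is at most $(\Gamma/r)|s_i|$ in absolute value. If $s_i\ne0$, then $|X_i^\top(\theta-\tilde\theta)|>T_0=AR\sqrt D$. For $A$ large, $i$ then belongs to the set $\mathcal S(a)$ of Lemma B.2, where $a$ is the direction of $\theta-\tilde\theta$. Therefore
$$\Big\|\sum_ic_iX_i\Big\|\le C\sqrt d\,\|c\|\quad\text{for every }c\text{ supported on }\{i:s_i\ne0\}.\tag{A.11}$$
The second term thus contributes at most $C|I_v|^{-1}d(\Gamma/r)\mu_b\le\Lambda\Gamma r\mu_b\le\epsilon\mu_b$.

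The third term is a Taylor remainder. By Lemma B.1 it is at most
$$C\frac{(\lambda_lT_l)^{D+1}}{(D+1)!}\le C(e/A)^{D+1}\le Cn^{-2}.$$
Since $\|\mathbb P_vXX^\top\|\le C$, it contributes at most $Cn^{-2}$.

*Proof of (A.9).* The trees are independent of the pilot. By (R1) and (A.6), w.h.p. $|X_i^\top(\theta_0-\tilde\theta)|\le T_0$ for all $i\in\mathcal I_1\cup\mathcal I_2$, so $\mu_b(\theta_0)=0$. The children satisfy $\|\hat\theta_{vk}-\theta_0\|\le\Lambda r$. By (3) at $\theta_0$, the left side of (A.9) is at most $\Lambda\epsilon r+\Lambda\eta+Cn^{-2}=o(r)$. This completes the induction.

**Step 4: candidates that pass (T1) and (T2).** Let $\theta$ be any such candidate. Then $\theta\in\tilde{\mathbb B}$ by Step 2. By (A.7), the norms $\|\Pi_v\|$ at level $l$ sum to at most $\epsilon^l$. For $a\in\{\xi,\zeta_b\}$, the test (T2) and (A.3) give
$$|a^\top\Pi_vQ\bar\psi_v(\theta)|\le CD|I_v|^{-1/2}\|\Pi_v\|\,\|a\|.\tag{A.12}$$
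Insert (A.8) and (A.12) into (4). The leaves contribute at most $\epsilon^AR\le n^{-2}$. We obtain
$$\big|a^\top\{\hat\theta_{o_b}-\theta+Q\bar\psi_{o_b}(\theta)\}\big|\le\|a\|\big(C_*\eta+C\epsilon\mu_b+\Lambda\epsilon n^{-1/2}\big).\tag{A.13}$$

It remains to control $\mu_b$. By (A.2), (A.6) and (A.9), we have $\|\hat\theta_{o_b}-\tilde\theta\|\le Cr$. This vector is independent of the other tree, so w.h.p. $|X_i^\top(\hat\theta_{o_b}-\tilde\theta)|\le T_0$ for all $i\in\mathcal I_{3-b}$. Since $s_iw_i=T_0|s_i|$,
$$\zeta_b^\top(\theta-\hat\theta_{o_b})=\sum_{i\in\mathcal I_{3-b}}s_i\{s_i+w_i-X_i^\top(\hat\theta_{o_b}-\tilde\theta)\}\ge d\mu_{3-b}^2 .$$
By (A.11), $\|\zeta_b\|\le Cd\mu_{3-b}$. Take $a=\zeta_b$ in (A.13), and in (A.12) at the root. This gives
$$\mu_{3-b}\le C_*\eta+CDn^{-1/2}+C\epsilon\mu_b,\qquad b=1,2.$$
Adding the two inequalities shows that $\mu_1+\mu_2\le C_*\eta+CDn^{-1/2}$.

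Now take $a=\xi$ in (A.13) and average over $b$. With $\hat\theta=(\hat\theta_{o_1}+\hat\theta_{o_2})/2$,
$$\big|\xi^\top(\hat\theta-\theta)+\xi^\top Q\bar\psi_{I_0}(\theta)\big|\le C_*\eta+\Lambda\epsilon n^{-1/2}.\tag{A.14}$$

**Step 5: the test (T3).** Let $\Delta=\varphi(Y,X^\top\theta_0+\sqrt r)-\varphi(Y,X^\top\theta_0-\sqrt r)$. Then $0\le\Delta\le C_0$, and $\mathbb E\Delta\le C\sqrt r$ because $m'$ is bounded. Distinguishing whether $|X^\top(\theta-\theta_0)|$ exceeds $\sqrt r$, condition (M) gives
$$\{\varphi(Y,X^\top\theta)-\varphi(Y,X^\top\theta_0)\}^2\le C_0\Delta+Cr^{-1}\{X^\top(\theta-\theta_0)\}^2.$$
The average of the right side over $I_0$ is $O_P(\sqrt r)$, uniformly on $\mathbb B$. Also $\max_{i\in I_0}|\xi^\top QX_i|\le C\sqrt D$ w.h.p. Hence $\sup_{\mathbb B}|\hat\sigma(\theta)-\hat\sigma(\theta_0)|=o_P(1)$.

Conditionally on the pilot, Chebyshev's inequality and (A.6) give
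$$\hat\sigma(\theta_0)=\sigma+o_P(1),\qquad\xi^\top(Q-J^{-1})\bar\psi_{I_0}(\theta_0)=o_P(n^{-1/2}).$$
By (A.14) and (T3), uniformly over retained $\theta$,
$$|\xi^\top(\theta-\hat\theta)|\le z_{\alpha/2}\sigma|I_0|^{-1/2}+C_*\eta+o_P(n^{-1/2}).$$

Finally, (R1) and (R3) imply $(P,\theta_0)\in\mathcal L(C)$. By (A.1), the bound (A.14) holds at $\theta_0$ with probability tending to one. Thus $\xi^\top\hat\theta$ is within $C_*\eta+o_P(n^{-1/2})$ of the center of ${\rm CI}^{\rm or}_\alpha$. ∎

### A.4 Proof of Theorem 3

Take $\xi$ to be the first basis vector. We use the following reduction. Suppose a mixture of laws $G_\theta^n$ with $\xi^\top\theta=0$ is at total variation distance less than $1/2-2\alpha$ from a mixture of laws $P^n$, where $(P,\theta_0)\in\mathcal L(K)$ and $\xi^\top\theta_0=t_*>0$. Under the first mixture, any interval in the definition of $W_{n,d}$ has, with positive probability, length at most $w$ while containing both $0$ and $t_*$. Hence $W_{n,d}\ge t_*$.

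The Kullback–Leibler divergence between $G_0^n$ and $G^n_{c\xi/\sqrt n}$ is $c^2/2$. This proves the first claim.

**Step 1: the perturbation.** Put $p=d-1$. For large $n$ we have $\lambda^2p/n\ge8\log n$. We may assume $\mathcal E_\ell(\lambda)>0$. Let $f$ be a positive multiple of the $L^2$-projection of $\ell'\nu$ onto the frequencies $\lambda\le|\omega|\le2\lambda$, normalized so that
$$n\|f\|_{L^2}^2=\tfrac18\,p\log\log n .$$
The function $f$ is real and continuous. Plancherel's theorem and Cauchy–Schwarz give
$$\int f\ell'\nu=\frac{\|f\|_{L^2}\,\mathcal E_\ell(\lambda)}{\sqrt{2\pi}},\qquad\|f\|_\infty^2\le\frac\lambda\pi\|f\|_{L^2}^2\le\frac{\log\log n}{\log n}.$$

Write $X=(U,X')$ with $X'\in\mathbb R^p$. Define a law $P_\beta$ as follows. The pair $(U,\varepsilon)$ has density
$$\nu(u)\nu(e)\{1-{\rm sign}(u)f(e)\},$$
the vector $X'$ is an independent standard normal, and $Y=\beta^\top X'-\varepsilon$. Setting $f=0$ gives $G_{(0,\beta)}$.

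**Step 2: the root moves.** At $\theta=(t,\beta)$ the score is $X\ell'(tU+\varepsilon)$. Its last $p$ coordinates have mean zero by independence. Let $\mathsf F(t)$ be the mean of its first coordinate under $P_\beta$. This function is continuous, and
$$\mathsf F(0)=-\|f\|_{L^2}\,\mathcal E_\ell(\lambda)/\pi\to0 .$$
For $t\ge0$, the variable $U\{\ell'(tU+\varepsilon)-\ell'(\varepsilon)\}$ is nonnegative. So $\mathsf F(t)-\mathsf F(0)$ is within a factor $1\pm\|f\|_\infty$ of its Gaussian value,
$$\frac t{\sqrt{1+t^2}}\int x\,\ell'\big(x\sqrt{1+t^2}\big)\nu(x)\,dx\asymp t,\qquad0\le t\le1.$$
The integral is positive because $\ell'$ is nondecreasing and nonconstant. Hence $\mathsf F$ has a zero $t_*$, independent of $\beta$, with
$$t_*\asymp\sqrt{d\log\log n/n}\ \mathcal E_\ell(\lambda).$$

Since $t_*\to0$, we have $\ell'(t_*U+\varepsilon)\to\ell'(\varepsilon)$ in every Gaussian $L^j$. Also $\|f\|_\infty\to0$. The Lyapunov ratio at $(t_*,\beta)$ therefore tends to $K_\ell$, uniformly over directions. Thus $(P_\beta,(t_*,\beta))\in\mathcal L(K)$ for large $n$.

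**Step 3: the second moment.** Mix both families over $\beta\sim N(0,s^2\mathrm{Id})$. All expectations below are under the Gaussian mixture. Put
$$F(\boldsymbol\varepsilon)=\prod_{i=1}^n\{1-{\rm sign}(U_i)f(\varepsilon_i)\}.$$
The likelihood ratio of the two mixtures is $L_s=\mathbb E[F\mid\text{data}]$. Hence $\mathbb EL_s^2=\mathbb E[F(\boldsymbol\varepsilon)F(\boldsymbol\varepsilon')]$, where $\boldsymbol\varepsilon'$ is a conditionally independent copy of $\boldsymbol\varepsilon$ given the data.

Let $\mathbf X$ be the $n\times p$ matrix with rows $X_i'$. Given the covariates, $\boldsymbol\varepsilon$ and $\boldsymbol\varepsilon'$ are jointly Gaussian standard vectors with cross-covariance $(\mathrm{Id}+s^2\mathbf X\mathbf X^\top)^{-1}$. As $s\to\infty$ this tends to $\mathrm{Id}-H$, where $H$ projects onto the columns of $\mathbf X$. The projection $H$ is uniformly distributed, has rank $p$, and is independent of the $U_i$.

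Since $F$ is bounded and continuous, we may pass to the limit and apply Lemma B.5 given the $U_i$. Averaging over their signs removes the terms linear in $f$, and we get
$$\lim_{s\to\infty}\mathbb EL_s^2\le\mathbb E\{1+\mathsf c(\Xi)\}^n\le\mathbb Ee^{n\mathsf c(\Xi)}.\tag{A.15}$$
Here $\Xi=\|Hx\|^2$ for a fixed unit vector $x$, and $\mathsf c(t)=\mathbb E[f(N)f(N')]$ for standard normals $N,N'$ with correlation $\varrho=\sqrt{1-t}$.

By the Hermite expansion, $\mathsf c$ is nonnegative and nonincreasing. Let $\tilde f$ be the convolution of $f$ with $N(0,1-\varrho)$. Then $\mathsf c(t)=\int\tilde f(\sqrt\varrho\,x)^2\nu(x)\,dx$. Since $\mathcal Ff$ vanishes on $(-\lambda,\lambda)$, for $0\le t\le1/2$ we have
$$\mathsf c(t)\le(2\pi\varrho)^{-1/2}e^{-(1-\varrho)\lambda^2}\|f\|_{L^2}^2\le e^{-t\lambda^2/2}\|f\|_{L^2}^2 .$$

Split the last expectation in (A.15) according to the value of $n\Xi/p$, and use (F5).

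- If $n\Xi/p\ge1/2$, then $n\mathsf c(\Xi)\le pn^{-2}\log\log n$. The contribution is at most $1+o(1)$.
- If $(\log n)^{-1/2}\le n\Xi/p<1/2$, then $n\mathsf c(\Xi)\le pe^{-4\sqrt{\log n}}\log\log n=o(p)$. The probability is at most $(\sqrt e/2)^{p/2}$. Since $p\to\infty$, the contribution is $o(1)$.
- If $n\Xi/p<(\log n)^{-1/2}$, the contribution is at most $(e/\sqrt{\log n})^{p/2}(\log n)^{p/8}=(e^4/\log n)^{p/8}=o(1)$.

So $\mathbb EL_s^2=1+o(1)$ when $s$ is chosen large enough for each $n$. The total variation distance between the mixtures tends to zero, and the reduction gives $W_{n,d}\ge t_*$. ∎

### A.5 Verification of (R2) and Proofs of Corollaries 1 and 2

All moments of $\mathsf k$ of positive order vanish. By Taylor's theorem, smoothing a function with a bounded $j$th derivative changes it by $O(\lambda^{-j})$ uniformly. In Corollary 1, (R2) therefore holds for every $h$, with a constant depending on $h$. Choosing $h$ with $h/(1+h)>1-\gamma$ proves that corollary.

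Now let $\ell'=q+q_\infty$ with $\mathcal T_q(\lambda)=O(\lambda^{-h})$ and $h\ge1/2$. The part $q_\infty$ is handled as above. Let $q_\lambda$ be the smoothed version of $q$. The Fourier transform of $q-q_\lambda$ vanishes on $[-\lambda/2,\lambda/2]$ and is at most $C|\mathcal Fq|$ in modulus. Hence $\|q-q_\lambda\|_{L^2}=O(\lambda^{-h})$.

If $h>1/2$, Cauchy–Schwarz on dyadic frequency bands gives $\|q-q_\lambda\|_\infty=O(\lambda^{1/2-h})$. The bound holds everywhere, because the monotone function $\ell'$ then agrees almost everywhere with a continuous function and so is continuous. If $h=1/2$, the same bound holds because $q$ is bounded.

A density with $\int p'^2\le C_0$ is bounded by a constant, which gives the second bound in (R2). Plancherel's theorem gives the third:
$$\Big|\int(q-q_\lambda)(t-y)\,p(y\mid x)\,dy\Big|\le\|q-q_\lambda\|_{L^2}\,\frac2\lambda\,\|p'(\cdot\mid x)\|_{L^2}.$$
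This proves Corollary 2.

It remains to check the orders in the table. Up to rapidly decreasing terms and a nonzero constant factor, $|\mathcal Fq(\omega)|$ equals:

- $|\omega|^{-1}$ for the quantile loss, whose score has one jump;
- $\omega^{-2}$ for the expectile loss, whose score has one kink;
- $|\sin(c\omega)|\,\omega^{-2}$ for Huber's loss, whose score has kinks at $\pm c$;
- $|\omega|^{-p}$ for the $L^p$ loss, whose score is homogeneous of degree $p-1$.

Integrating the squares gives the stated values of $h$. ∎

### A.6 Proof of Theorem 4

Under $G_\theta$ we have $J=\mathbb E[\varepsilon\ell'(\varepsilon)]\,\mathrm{Id}$ and $V=\mathbb E[\ell'(\varepsilon)^2]\,\mathrm{Id}$. So (R1) and (R3) hold uniformly in $\theta$ and $d$. By Section A.5, (R2) holds whenever $h\ge1/2$ and $\mathcal T_q=O(\lambda^{-h})$. Theorems 1 and 2, applied at level $\alpha/2$, then give
$$W_{n,d}\le C\{n^{-1/2}+\eta_{n,d}(h)\}.\tag{A.16}$$

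For the lower bounds we compare $q$ with $\ell'\nu$. Let $F\in L^2$ and let $\chi$ be a Schwartz function. Splitting $\mathcal F\chi$ at $|\omega|=\lambda/2$ and using Young's inequality gives
$$\mathcal T_{F\chi}(\lambda)\le C\,\mathcal T_F(\lambda/2)+O(\lambda^{-j})\quad\text{for every }j.$$
Apply this to $(F,\chi)=(q,\nu)$ and to $(q\nu,\chi_0/\nu)$, where $\chi_0$ is a smooth cutoff equal to one on the support of $q$. The function $q_\infty\nu$ is Schwartz. It follows that each of the properties "$O(\lambda^{-h})$" and "$\asymp\lambda^{-h}$" holds for $\mathcal T_q$ if and only if it holds for $\mathcal T_{\ell'\nu}$. Also
$$\mathcal T_{\ell'\nu}(\lambda)^2=\sum_{j\ge0}\mathcal E_\ell(2^j\lambda)^2.\tag{A.17}$$

*Part 1.* For a large fixed $k$ and all large $\lambda$, we have $\mathcal T_{\ell'\nu}(2^k\lambda)\le\mathcal T_{\ell'\nu}(\lambda)/2$. By (A.17), some $j<k$ has $\mathcal E_\ell(2^j\lambda)\ge c\lambda^{-h}$. Take $\lambda=3\sqrt{n\log n/d}$. For $\log n\le d\le n^{1-\gamma}$, Theorem 3 applies at frequency $2^j\lambda$ and gives $W_{n,d}\ge c\,\eta_{n,d}(h)$. For $d<\log n$, the bound $W_{n,d}\ge c/\sqrt n$ suffices. With (A.16), this proves part 1.

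*Part 2.* If $\kappa<\kappa_*$, choose $h\ge1/2$ with $\mathcal T_q=O(\lambda^{-h})$ and $\kappa<h/(1+h)$, and apply (A.16).

If $\kappa>\kappa_*$, choose $h>h_*$ with $\kappa>h/(1+h)$. By (A.17), $\mathcal E_\ell(\lambda)\ge\lambda^{-h}$ for arbitrarily large $\lambda$. For each such $\lambda$, take the largest $n$ with $3\sqrt{n\log n/d}\le\lambda$. Then $\lambda\le4\sqrt{n\log n/d}$. Along these $n$, Theorem 3 gives
$$\sqrt n\,W_{n,d}\ge c\sqrt n\,\eta_{n,d}(h)\to\infty.$$
Finally, by Sobolev embedding, $h_*=\infty$ if and only if $q$ is infinitely differentiable. ∎

## Appendix B. Useful Lemmas

We use the following standard results.

**(F1)** (Shao, 2005.) For $N$ i.i.d. centered variables with unit variance, the law of $\sum W_i/(\sum W_i^2)^{1/2}$ is within Kolmogorov distance $C\,\mathbb E|W|^3/\sqrt N$ of $N(0,1)$, with $C$ absolute.

**(F2)** (Boucheron et al., 2013, Theorem 2.10.) If $\mathbb E|W|^j\le\frac{j!}2\mathsf v\,\mathsf b^{j-2}$ for all $j\ge2$, then the mean of $N$ independent copies is within $\sqrt{2\mathsf vx/N}+\mathsf bx/N$ of $\mathbb EW$ with probability at least $1-2e^{-x}$.

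**(F3)** (Bernstein.) A bounded function whose Fourier transform is supported in $[-\lambda,\lambda]$ satisfies $\|F'\|_\infty\le\lambda\|F\|_\infty$. By duality, the same holds for functions with values in a Hilbert space.

**(F4)** (Janson, 1997, Chapter 4.) Identify the $j$th Wiener chaos of $\boldsymbol\varepsilon\sim N(0,\mathrm{Id})$ with the symmetric $j$-tensors on $\mathbb R^n$. For an orthogonal projection $S$, conditional expectation given $S\boldsymbol\varepsilon$ acts as $S^{\otimes j}$. If $\boldsymbol\varepsilon'$ is a jointly Gaussian standard vector with cross-covariance $\varrho\,\mathrm{Id}$, then $\mathbb E[F(\boldsymbol\varepsilon)F(\boldsymbol\varepsilon')]=\sum_j\varrho^j\,\mathbb EF_j^2$, where $F_j$ are the chaos components of $F$.

**(F5)** (Dasgupta and Gupta, 2003, Lemma 2.2.) For a uniformly random projection $H$ of rank $p<n$ and a unit vector $x$, we have $\mathbb P(\|Hx\|^2\le tp/n)\le(te^{1-t})^{p/2}$ for $0<t<1$.

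Lemmas B.1–B.4 use the assumptions and conventions of Section A.3. Let $m_\lambda(x,t)=\mathbb E[\varphi_\lambda(Y,t)\mid x]$.

**Lemma B.1.** *For $\lambda\ge1$ and $j\ge1$, with $C$ independent of $j$,*
$$|\varphi_\lambda^{(j)}|\le C\lambda^j,\qquad\mathbb E[(\varphi_\lambda^{(j)})^2\mid x]\le C\lambda^{2j-1},\qquad|m_\lambda^{(j+1)}|\le C\lambda^{j-1/2}.$$
*The derivative $m'$ exists, $|m'|\le C$, and*
$$|m'_\lambda(x,t)-m'(x,t')|\le C(\lambda^{-1/2}+|t-t'|^{1/2}).$$
*Finally,*
$$\mathbb E\big[\{\rho_\lambda(Y,t)-\rho_\lambda(Y,t')\}^2\mid x\big]\le C\lambda^{-2h}(\lambda|t-t'|)^{1/2}.\tag{B.1}$$

*Proof.* For $\lambda\in[1,2)$, the derivative
$$\varphi'_\lambda(y,t)=\lambda\int\{\varphi(y,t-s/\lambda)-\varphi(y,t)\}\,\mathsf k'(s)\,ds$$
is bounded by (M), and so is $\varphi''_\lambda$ by (F3).

For any $\lambda\ge1$, the difference $\varphi_{2\lambda}-\varphi_\lambda=\rho_\lambda-\rho_{2\lambda}$ has spectrum in $[-2\lambda,2\lambda]$. By (R2) and $h\ge1/2$, its supremum, conditional $L^2$ norm and conditional mean are at most $C$, $C\lambda^{-1/2}$ and $C\lambda^{-3/2}$. Applying (F3) and summing over dyadic scales gives the three bounds for $j=1$. Each further derivative costs a factor $\lambda$ by (F3).

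Next, $|m'_{2\lambda}-m'_\lambda|\le C\lambda^{-1/2}$. So $m'$ exists, is bounded, and satisfies $|m'-m'_\lambda|\le C\lambda^{-1/2}$. Consequently
$$|m'(x,t)-m'(x,t')|\le C(\lambda^{-1/2}+\lambda^{1/2}|t-t'|)\quad\text{for all }\lambda\ge1.$$
Taking $\lambda=1/|t-t'|$ when $|t-t'|\le1$, and using boundedness otherwise, shows that $m'$ is $1/2$-Hölder. This gives the second claim.

For (B.1), put $y_0=\lambda|t-t'|$. If $y_0\ge1$, use (R2). Otherwise let $\lambda'=\lambda y_0^{-1/2}$ and write $\rho_\lambda=(\varphi_{\lambda'}-\varphi_\lambda)+\rho_{\lambda'}$. By (F3) and (R2), the conditional $L^2$ norm of the increment is at most
$$C\lambda'|t-t'|\lambda^{-h}+C\lambda'^{-h}\le C\lambda^{-h}y_0^{1/4}.\qquad∎$$

**Lemma B.2.** *There is $C_1=C_1(C_0)$ such that the following holds w.h.p., with $\tau=C_1\sqrt D$ and $\mathcal S(a)=\{i\in[n]:|a^\top X_i|>\tau\}$:*
$$\max_i\|X_i\|\le\sqrt n,\qquad\sup_{\|a\|=1}\Big\|\sum_{i\in\mathcal S(a)}X_iX_i^\top\Big\|\le Cd,$$
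*and every block satisfies $\|\mathbb P_IXX^\top\|+\mathbb P_I\varphi^2(Y,X^\top\theta_0)\le C$. Moreover, $\mathbb E[(a^\top X)^2\mathbf 1\{|a^\top X|>\tau\}]\le C/n$ for unit $a$.*

*Proof.* For a fixed set $S$ and unit vector $a$, Markov's inequality gives
$$\mathbb P\Big(\sum_{i\in S}(a^\top X_i)^2>C_0^2x\Big)\le2^{|S|}e^{-x}.$$
A union bound over a $1/4$-net of size $9^d$ gives the bound on $\|\mathbb P_IXX^\top\|$, since $|I|\gg d+D$. The same inequality without a net bounds $\mathbb P_I\varphi^2$.

A further union bound over the at most $n^{|S|}$ sets of each size shows that w.h.p.
$$\Big\|\sum_{i\in S}X_iX_i^\top\Big\|\le C_2(d+|S|D)\quad\text{for all }S\subseteq[n].$$
Singletons give the bound on $\|X_i\|$. For $S=\mathcal S(a)$ we get $C_1^2D|S|\le C_2(d+|S|D)$. If $C_1^2\ge2C_2$, then $|S|D\le d$, and the display is at most $2C_2d$. The last claim follows from (R1) for $C_1$ large. ∎

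**Lemma B.3.** *For a block $I$ and $\lambda\in\{1/r,\lambda_0,\dots,\lambda_{A-1}\}$, w.h.p.*
$$\sup_{\theta\in\mathbb B}\big\|\mathbb P_I[X\rho_\lambda(Y,X^\top\theta)]\big\|\le C_*r\lambda^{-h}\sqrt{(n/|I|)\log\log n}+C\lambda^{-1-h}.$$

*Proof.* It suffices to bound the averages of $F_\theta=a^\top X\rho_\lambda(Y,X^\top\theta)$ for $a$ in a $1/2$-net of the sphere of size $5^d$. By (R2), $|\mathbb EF_\theta|\le C\lambda^{-1-h}$.

Put $\mathsf b=C\lambda^{1/2-h}$. By (R1) and (R2), $F_\theta$ satisfies the hypothesis of (F2) with $\mathsf v=C\lambda^{-2h}$. By (B.1) and Cauchy–Schwarz, so does $F_\theta-F_{\theta'}$, with $\mathsf v=C\lambda^{-2h}(\lambda\|\theta-\theta'\|)^{1/2}$.

For $0\le j\le j_*=\lceil(h+3)\log_2n\rceil$, let $\mathcal N_j$ be a $2^{-j}/\lambda$-net of $\mathbb B$. Since $R\lambda\le\Lambda$, we may take $\log|\mathcal N_j|\le C_*d(j+\log\log n)$. Link each point of $\mathcal N_j$ to a nearest point of $\mathcal N_{j-1}$.

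Apply (F2) to the points of $\mathcal N_0$ and to the links at stage $j$, with $x_j=C_*nr^2(j+\log\log n)$ and $\mathsf v_j=C\lambda^{-2h}2^{-j/2}$. Summing over $j$ gives, w.h.p.,
$$\max_a\max_{\theta\in\mathcal N_{j_*}}|\mathbb P_IF_\theta-\mathbb EF_\theta|\le C_*r\lambda^{-h}\sqrt{(n/|I|)\log\log n}+\Lambda r^2\mathsf b .$$
The last term is at most $\Lambda\sqrt r\cdot r\lambda^{-h}$, which is of lower order.

It remains to pass from the net to $\mathbb B$. Each $\theta\in\mathbb B$ has a neighbor $\theta'\in\mathcal N_{j_*}$ with $\max_i|X_i^\top(\theta-\theta')|\le\iota:=n^{-h-2}$, by Lemma B.2. Monotonicity of $\varphi$ and Lemma B.1 give, on the sample,
$$|F_\theta-F_{\theta'}|\le|a^\top X|(\Delta_{\theta'}+C\lambda\iota),\qquad\Delta_{\theta'}=\varphi(Y,X^\top\theta'+\iota)-\varphi(Y,X^\top\theta'-\iota).$$
Since $\lambda\le n$, we have $\lambda\iota\le\lambda^{-h}/n$. Therefore $0\le\Delta_{\theta'}\le C\mathsf b$ by (R2), while $\mathbb E[\Delta_{\theta'}\mid X]\le C\iota$. By (F2) and a union bound over $a$ and $\theta'$, w.h.p.
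$$\mathbb P_I|F_\theta-F_{\theta'}|\le C\lambda\iota+\Lambda r^2\mathsf b=o(r\lambda^{-h}).\qquad∎$$

**Lemma B.4.** *Let $\Gamma\ge1$, and let $g(Z,\theta)$ be a nonrandom function such that, for $\theta,\theta'\in\mathbb B$,*
$$|g|\le\Gamma/r,\qquad\mathbb E[g^2\mid X]\le\Gamma^2/r,\qquad|g(Z,\theta)-g(Z,\theta')|\le n^2|X^\top(\theta-\theta')|,$$
$$\big|\mathbb E[g(Z,\theta)\mid X]-m'(X,X^\top\theta_0)\big|\le\Gamma\big(\sqrt r+|X^\top x_\theta|^{1/2}\big)$$
*for some nonrandom $x_\theta$ with $\|x_\theta\|\le2R$. Then for every block $I$, w.h.p.*
$$\sup_{\theta\in\mathbb B}\big\|\mathbb P_I[XX^\top g(Z,\theta)]-J\big\|\le\Lambda\Gamma\sqrt r .$$

*Proof.* It suffices to bound the quadratic form at each $a$ in a $1/4$-net of the sphere. The last assumption and (R1) give
$$|\mathbb E[(a^\top X)^2g]-a^\top Ja|\le C\Gamma\sqrt R.$$
Split $(a^\top X)^2g$ according to whether $|a^\top X|>\tau$. By Lemma B.2, the part with $|a^\top X|>\tau$ has empirical and population means at most $C(\Gamma/r)d/|I|\le\Lambda\Gamma r$ in absolute value.

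The other part is bounded by $\tau^2\Gamma/r$ and has second moment at most $C\Gamma^2/r$. Apply (F2) with $x=Cnr^2D$, for all $a$ in the net and all $\theta$ in an $n^{-5}$-net of $\mathbb B$. The deviation is at most $\Lambda\Gamma(\sqrt r+r)$. The Lipschitz condition and $\max_i\|X_i\|\le\sqrt n$ make the discretization error $O(n^{-2})$. ∎

**Lemma B.5.** *Let $H$ be a uniformly random orthogonal projection of rank $p<n$, independent of $\boldsymbol\varepsilon\sim N(0,\mathrm{Id})$. Let $\Xi=\|Hx\|^2$ for a fixed unit vector $x$. For every square-integrable $F$,*
$$\mathbb E\Big[\big(\mathbb E[F(\boldsymbol\varepsilon)\mid H,(\mathrm{Id}-H)\boldsymbol\varepsilon]\big)^2\Big]\le\mathbb E[F(\boldsymbol\varepsilon)F(\boldsymbol\varepsilon'')],$$
*where, given $\Xi$, the vectors $\boldsymbol\varepsilon,\boldsymbol\varepsilon''$ are jointly Gaussian and standard, with cross-covariance $\sqrt{1-\Xi}\,\mathrm{Id}$.*

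*Proof.* Let $\mathcal A$ be the average over $H$ of the conditional expectation operators. The left side equals $\langle F,\mathcal AF\rangle$. The operator $\mathcal A$ is self-adjoint, and by (F4) it preserves each chaos.

Identify a symmetric $j$-tensor with the homogeneous polynomial $\mathsf P$ of degree $j$ that it defines on $\mathbb R^n$. By (F4), $(\mathcal A\mathsf P)(x)=\mathbb E\,\mathsf P((\mathrm{Id}-H)x)$. Homogeneity gives
$$\sup_{\|x\|=1}|(\mathcal A\mathsf P)(x)|\le\mathbb E\big[(1-\Xi)^{j/2}\big]\sup_{\|x\|=1}|\mathsf P(x)|.$$
So every eigenvalue of $\mathcal A$ on the $j$th chaos is at most $\mathbb E[(1-\Xi)^{j/2}]$. Since $\mathcal A$ is self-adjoint and each chaos is finite-dimensional,
$$\langle F,\mathcal AF\rangle\le\sum_j\mathbb E\big[(1-\Xi)^{j/2}\big]\,\mathbb EF_j^2.$$
By (F4), this sum is the right side of the claim. ∎
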